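\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,parskip,geometry}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\renewcommand\H{\mathcal H}
\newcommand\E{\mathcal E}
\newcommand\one{\mathbf 1}
\newcommand\eps{\varepsilon}
\newcommand\spt{\operatorname{spt}}
\newcommand\dist{\operatorname{dist}}
\renewcommand\div{\operatorname{div}}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}{Lemma}[part]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{part}

\begin{document}

\title[Circle-valued maps of least variation]{A structure theory for circle-valued maps of least variation, with applications to area minimising hypersurfaces mod $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study maps from an open subset of $\R^{n+1}$ to the circle $\R/\Z$ which minimise total variation, jumps being measured by arc length. Area minimising hypersurfaces mod $p$, for all $p$ at once, are the minimisers with values in finite subgroups. A general minimiser is a continuum of minimal hypersurfaces sharing a free boundary, its vortex set, and the associated varifold need not be rectifiable. We prove an $\eps$-regularity theorem near every non-flat cylindrical cone, with constants independent of the number of sheets, of their weights and of the angles between neighbouring sheets. It follows that the vortex set of any minimiser is an embedded $(n-1)$-dimensional $C^{1,\alpha}$ submanifold, along which tangent maps are unique, away from the points where a tangent map is a planar jump of size $1/2$ and a set of dimension at most $n-2$. It also follows that the regularity theory at classical singularities of area minimising hypersurfaces mod $p$ holds uniformly in $p$ and passes to the limit $p\to\infty$.
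\end{abstract}

\maketitle

\part{Introduction, the main theorem, and notation}
\setcounter{section}{1}

An area minimising hypersurface mod $p$ can have classical singularities, along which $p$ sheets meet at a common boundary. Their regularity was established by Taylor \cite{Tay} for $p=3$ in $\R^3$, by Simon \cite{Sim93} for $p=3$ in all dimensions, and by White \cite{Whi79} for $p=4$. For general $p$ it is due to De~Lellis--Hirsch--Marchese--Spolaor--Stuvard \cite{DHMSS}, and it also follows from Wickramasekera's theory of stable varifolds \cite{Wic}; see \cite[Theorems C and E]{MW}. Points with a planar tangent cone were treated by White \cite{Whi86} for multiplicity below $p/2$, and by Minter--Wickramasekera \cite{MW} for multiplicity $p/2$. More recent developments are described in \cite{MS}.

In all of these results $p$ is fixed and the constants depend on it. Each sheet then carries a definite fraction of the mass, so that closeness to a cone in the sense of measures controls every sheet. After division by $p$, however, all the mod $p$ problems are instances of a single problem: to minimise the total variation of a map into the circle. This is the relaxed $W^{1,1}$ problem for circle-valued maps of Giaquinta--Modica--Sou\v cek \cite{GMS}; see also \cite{BM}. Its minimisers may have infinitely many sheets of infinitesimal weight. The basic example is the polar angle about a subspace of codimension two, whose energy is spread over all of $\R^{n+1}$. The regularity theory of integral varifolds, including the recent dimension bound \cite{OAI}, does not apply to such an object, and we know of no previous regularity theorem for the vortex set of a minimiser when $n\geq2$.

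Here we prove such a theorem. Theorem~\ref{A} is an $\eps$-regularity theorem near cylindrical cones, Theorem~\ref{B} is the resulting partial regularity theorem, and Theorem~\ref{C} is the application to currents mod $p$.

Two questions are not settled here. We do not obtain, for general circle-valued maps, an analogue of the theorem of \cite{MW} at flat points of density $1/2$. Nor do we classify the cones arising in the lower strata. For a fixed finite $p$, the qualitative conclusion of Theorem~\ref{A} is the known result recalled above. What is new is the case of infinitely many sheets, and the uniformity in $p$.

\textbf{Guide to the paper:} Theorem~\ref{A} is stated in Section~\ref{main}. Part~2 contains the basic properties of minimisers and deduces Theorems~\ref{B} and~\ref{C} from Theorem~\ref{A}. Part~3 contains the proof of Theorem~\ref{A}.

\subsection{Minimisers, pages, and books}
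Let $n\ge2$, let $U\subset\R^{n+1}$ be open, and let $\T=\R/\Z$, with distance $|a-b|_\T$. We consider maps $u:U\to\T$ which have a lift $w\in BV_{\rm loc}(U;\R)$. By \cite{DI}, this holds exactly when $e^{2\pi iu}\in BV_{\rm loc}$. The \emph{energy measure} of $u$ is
\[
\mu_u=|D^dw|+|w^+-w^-|_\T\,\H^n\llcorner J_w ,
\]
where $D^dw$ is the diffuse part of $Dw$ and $J_w$ is the jump set. It does not depend on the lift. We call $u$ a \emph{minimiser} if $\mu_u(W)\le\mu_v(W)$ whenever $W\Subset U$ is open and $v=u$ outside a compact subset of $W$.

We identify an $n$-current of locally finite mass with its normal vector measure. Thus $D\one_F$ is, up to a fixed sign, the boundary of the set $F$. Let $S$ be the integer rectifiable current on $J_w$ whose multiplicity is an integer nearest to $w^+-w^-$. Ties occur only at jumps of size $1/2$, and we break them in any measurable way. Then $|Dw-S|=\mu_u$.

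For almost every $c$ the function $\lfloor w-c\rfloor$ lies in $BV_{\rm loc}$. For these $c$ we define the \emph{page}
\[
T_c=D\lfloor w-c\rfloor-S=\nu_c\,|T_c| .
\]
It is an integer rectifiable current depending only on $c\in\T$, and it should be thought of as the level set $\{u=c\}$. All pages have the same boundary $-\partial S$. The \emph{vortex set} of $u$ is
\[
\Gamma=\Gamma_u=\spt\partial S .
\]
If $w$ can be chosen with jumps in $\Z$, as happens when $u\in W^{1,1}$, then $\Gamma$ is the support of the distributional Jacobian of $e^{2\pi iu}$.

The model singularities are as follows. Let $L$ be an $(n-1)$-dimensional subspace, and identify $L^\perp$ isometrically with $\R^2$. Let $J$ be the rotation of $\R^2$ by $\pi/2$. Let $\vartheta:\R\to\R$ be non-decreasing with $\vartheta(c+1)=\vartheta(c)+2\pi$, and set
\[
\tau_c=(\cos\vartheta(c),\sin\vartheta(c)),\qquad N_c=J\tau_c,\qquad H_c=L+[0,\infty)\tau_c .
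\]
Suppose that $\int_\T\tau_c\,dc=0$. The \emph{book} $b$ determined by these data is the generalised inverse of $\vartheta$, evaluated at the polar angle about $L$ and reduced mod $1$. We call $L$ its \emph{spine}, and we define
\[
\kappa(b)=\min\Big\{\int_\T(e\cdot\tau_c)^2\,dc\;:\;e\in L^\perp,\ |e|=1\Big\}.
\]

If $\kappa(b)=0$, then $b$ takes two antipodal values on the two sides of a hyperplane, and we call $b$ a \emph{half jump}. If $\kappa(b)>0$, the balancing condition shows that every jump of $b$ is less than $1/2$ and that every jump of $\vartheta$ is less than $\pi$. In this case the pages of $b$ are the half-hyperplanes $H_c$, oriented by $N_c$. By Helly's theorem, the books with $\kappa(b)\ge\kappa$ form a compact subset of $L^1_{\rm loc}$.

\subsection{The main result: Theorem A}\label{main}

\begin{thmx}\label{A}
Let $\kappa,\gamma>0$ and $\alpha\in(0,1)$. There exist $\eps=\eps(n,\kappa,\alpha,\gamma)>0$ and $\rho=\rho(n,\kappa,\alpha)>0$ with the following property. Let $u$ be a minimiser in $B_2$, let $b$ be a book with spine $L$ and $\kappa(b)\ge\kappa$, and suppose that
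\[
\int_{B_2}|u-b|_\T\le\eps .
\]
Then:
\begin{itemize}
\item[(i)] in $B_{1/2}$, the vortex set $\Gamma$ is the graph of a function $\zeta:L\cap B_{2/3}\to L^\perp$ with $\|\zeta\|_{C^{1,\alpha}}\le\gamma$;
\item[(ii)] at each $x\in\Gamma\cap B_{1/2}$ the map $u$ has a unique tangent map; this is a book $b^x$ with $\kappa(b^x)\ge\kappa/2$, and its normals $N^x_c$ satisfy
\[
r^{-n}\int_\T\int_{B_r(x)}|\nu_c-N^x_c|^2\,d|T_c|\,dc\le\gamma r^{2\alpha}\qquad\text{for all }r\in(0,\rho];
\]
\item[(iii)] in the $\rho$-neighbourhood of $\Gamma\cap B_{1/2}$, every page is an embedded $C^{1,\alpha}$ hypersurface of multiplicity one with boundary $\Gamma$, and it is smooth away from $\Gamma$.
\end{itemize}
\end{thmx}

\textbf{Remark:} The constant $\eps$ must depend on $\kappa$, even for hypersurfaces mod $4$. The union of a plane and a tangent piece of Enneper's surface is area minimising mod $4$ (see \cite{Whi79,MS}). Its rescalings converge to a half jump, and hence lie arbitrarily close to books with $\kappa>0$. Their singular sets are not graphs over a line.

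\subsection{A brief discussion of the proof of Theorem A}
We prove decay of an excess by blowing up. The overall scheme is Simon's \cite{Sim93}, as is the idea of controlling the position of the singular set by applying the monotonicity formula at each of its points.

The difficulty is that nothing is known in advance about the pages near the spine. The current $\partial S$ might have infinite mass, and a set of pages of small measure is invisible in $\mu_u$. Two observations deal with this.

First, all pages have the same boundary. The flux of a divergence free field through $T_c$ is therefore independent of $c$. If the field depends linearly on $\tau_c$, the fluxes sum to zero, however rough $\Gamma$ is. This is a localised form of the paired calibrations of Lawlor--Morgan \cite{LM}. Combined with the monotonicity formula it gives the height bound. Combined with the first variation formula it shows that no excess concentrates on the spine. No graphical approximation near the spine is needed.

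Second, each page is area minimising by itself. If $u$ is close to a book on a large ball, the boundary regularity theorem of Hardt--Simon \cite{HS} forces \emph{every} page to be close to a half-hyperplane. The linearised problem is then a system for a continuum of harmonic functions, and it decouples after one averaging.

\subsection{Notation}
We write $B_r(x)$ for open balls in $\R^{n+1}$, with $B_r=B_r(0)$, and $\omega_n$ for the volume of the unit ball in $\R^n$. We set
\[
\Theta_u(x,r)=\frac{\mu_u(B_r(x))}{\omega_nr^n}.
\]
The symbol $\iint F$ abbreviates $\int_\T\int F\,d|T_c|\,dc$, where $F$ may depend on $c$. Distances between subspaces are distances between the orthogonal projections onto them.

We use freely the interior regularity and compactness theory of area minimising hypersurfaces \cite{Sim83}. We also use the following result.

\textbf{Boundary regularity} \cite{HS}. \emph{Let $T$ be an area minimising integer rectifiable $n$-current in an open subset of $\R^{n+1}$, whose boundary is an embedded oriented $C^{1,\alpha}$ submanifold with multiplicity one. Near each boundary point, either $T$ is a $C^{1,\alpha}$ hypersurface with boundary, of multiplicity one, or $\spt T$ is a smooth hypersurface containing $\spt\partial T$ in its interior.}

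\part{Basic properties of minimisers, and applications}
\setcounter{section}{2}
\setcounter{subsection}{0}

\subsection{Pages}
Directly from the definition,
\begin{equation}\label{diff}
T_c-T_{c'}=D\one_{\{u\in[c,c')\}}\qquad\text{for }c<c'<c+1 .
\end{equation}
Moreover
\begin{equation}\label{coarea}
\int_\T T_c\,dc=Dw-S,\qquad \int_\T|T_c|\,dc=\mu_u .
\end{equation}
Off $J_w$, this is the coarea formula. At a point of $J_w$ where $Dw-S$ has multiplicity $m\in[-\frac12,\frac12]$, the multiplicity of $T_c$ is $\operatorname{sign}m$ for a set of $c$ of measure $|m|$, and is zero otherwise. In particular, almost every page has multiplicity one.

To estimate the energy of competitors we use that
\begin{equation}\label{comp}
\mu_v\le|Dw'-S'|
\end{equation}
for any lift $w'$ of $v$ and any integer rectifiable current $S'$.

\begin{lemma}\label{pages}
Let $u$ be a minimiser in $U$.
\begin{itemize}
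\item[(a)] Every page is area minimising: $|T_c|(B)\le|T_c+Dg|(B)$ for each ball $B\Subset U$ and each $g\in BV(U;\Z)$ with compact support in $B$.
\item[(b)] If $B_r(x)\Subset U$, then $\mu_u(B_r(x))\le Cr^n$ and $|T_c|(B_r(x))\le Cr^n$, where $C=C(n)$.
\item[(c)] Let $X_c$ be a measurable family of vector fields, bounded in $C^1$ and supported in a fixed compact subset of $U$. If each $X_c$ agrees near $\Gamma$ with one field $X\in C^1_c(U;\R^{n+1})$, then $\iint\div_{T_c}X_c=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Fix a page $T_{c_0}$. For $c\in I=(c_0-\lambda,c_0)$, with $\lambda<1$, put $f_c=\lfloor w-c\rfloor-\lfloor w-c_0\rfloor$. This function takes the values $0$ and $1$, and it decreases pointwise to $0$ as $c\uparrow c_0$. After an arbitrarily small change of the radius of $B$, compare $u$ with the map having lift
\[
w+\int_I(g-f_c\one_B)\,dc .
\]
By \eqref{coarea} and \eqref{comp},
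\[
\frac1\lambda\int_I|T_c|(B)\,dc\le|T_{c_0}+Dg|(B)+\frac1\lambda\int_I\int_{\partial B}f_c\,d\H^n\,dc .
\]
Now let $\lambda\to0$ and use the lower semicontinuity of mass.

(b) Comparison with a constant gives $\mu_u(B)\le\H^n(\partial B)$. By (a) and \eqref{diff}, we have $|T_c|(B)\le|T_{c'}|(B)+\H^n(\partial B)$. Integrate this in $c'$.

(c) Pushing $w$ and $S$ forward by the flow of $X$, and using \eqref{comp}, gives $\iint\div_{T_c}X=0$. The field $X_c-X$ is supported away from $\Gamma$, where $T_c$ is stationary by (a).
\end{proof}

Covering by balls, we obtain from (b) a bound which we shall use repeatedly. If $u$ is a minimiser in $B_2$, $L$ is an $(n-1)$-dimensional affine subspace and $\delta\in(0,1)$, then
\begin{equation}\label{tube}
|T_c|\big(B_{3/2}\cap\{\dist(\cdot,L)<\delta\}\big)\le C\delta\qquad\text{for every page.}
\end{equation}

The energy is lower semicontinuous under $L^1$ convergence. Indeed, the coarea formula gives
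\[
\mu_u=\frac12\int_\T|D\one_{\{u\in[c,c+1/2)\}}|\,dc ,
\]
and Fatou's lemma applies. By (b), any sequence of minimisers $u_j$ has a subsequence converging in $L^1_{\rm loc}$ to some $u$. Gluing a competitor for $u$ to $u_j$ across a generic sphere $\partial B$ costs at most $\int_{\partial B}|u_j-u|_\T$. Hence $u$ is a minimiser and $\mu_{u_j}\rightharpoonup\mu_u$.

By (c), the integral over $c$ of the varifolds of the pages is a stationary varifold with weight $\mu_u$. The monotonicity formula therefore holds, so $\Theta_u(x,r)$ is non-decreasing in $r$. We write $\Theta_u(x)$ for its limit as $r\to0$. If $\Theta_u(0,r)$ is constant in $r$, then $x\cdot\nu_c=0$ almost everywhere, and \eqref{diff} shows that $u$ is homogeneous of degree zero.

The usual consequences follow. Tangent maps exist and are homogeneous minimisers. For a homogeneous minimiser, the density is largest at the origin, and the set where this value is attained is the subspace along which the map is invariant. Finally, the points at which no tangent map is invariant along a subspace of dimension $k+1$ form a set of Hausdorff dimension at most $k$ \cite{Whi97}.

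\subsection{Absence of vortices below density $1/2$}
The next lemma is a version, independent of $p$, of the principle behind White's theorem \cite{Whi86}.

\begin{lemma}\label{lift}
Let $u_j$ be minimisers in $B_1$ converging in $L^1$ to a map with values in a closed arc of length less than $1/2$. Then there is an arc of length less than $1/2$ in which $u_j|_{B_{1/2}}$ takes its values for all large $j$. In particular $\Gamma_{u_j}\cap B_{1/2}=\emptyset$.
\end{lemma}

\begin{proof}
We may assume that the given arc is $[-t_0,t_0]$. Fix $t_1\in(t_0,1/4)$, and drop the index $j$. If $\psi$ is Lipschitz and $1$-periodic, then $\psi(w)=\psi(0)+\int_0^1\psi'(c)\lfloor w-c\rfloor\,dc$. Since $\int_0^1\psi'=0$, it follows that
\begin{equation}\label{chain}
|D\psi(w)|\le\int_0^1|\psi'(c)|\,|T_c|\,dc .
\end{equation}

For $t\in[t_0,t_1]$, let $\psi_t$ be the periodic function which is the identity on $[-t,t]$ and is affine on $[t,1-t]$. On the second interval, $|\psi_t'|\le\lambda$, where $\lambda=2t_1/(1-2t_1)<1$. Put $g_t=(|u|_\T-t)_+$, and note that $|u-\psi_t(w)|_\T\le2g_t$.

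Compare $u$ with the map which equals $\psi_t(w)$ in $B_r$ and $u$ elsewhere. Applying \eqref{chain} to both $\psi_t(w)$ and $g_t$, we find for almost every $r$ that
\[
(1-\lambda)|Dg_t|(B_r)\le(1-\lambda)\int_t^{1-t}|T_c|(B_r)\,dc\le2\int_{\partial B_r}g_t .
\]
Average in $r$, and apply the inequalities of Sobolev, H\"older and Chebyshev. For $\frac12\le r<r'\le1$ and $t_0\le t<t'\le t_1$ this gives
\[
\int_{B_r}g_{t'}\le\frac{C}{(r'-r)(t'-t)^{1/(n+1)}}\Big(\int_{B_{r'}}g_t\Big)^{1+\frac1{n+1}} .
\]
By De~Giorgi's iteration, $g_{t_1}=0$ in $B_{1/2}$ once $\int_{B_1}g_{t_0}$ is small enough.

Let $\tilde w$ be the lift of $u$ in $B_{1/2}$ with values in $[-t_1,t_1]$. Its jumps are less than $1/2$. Hence $S=D(w-\tilde w)$ in $B_{1/2}$, and so $\partial S=0$ there.
\end{proof}

The following lemma extends the description of cylindrical cones mod $p$ in \cite[Proposition 3.5]{DHMSS}.

\begin{lemma}\label{cyl}
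A homogeneous minimiser which is invariant along an $(n-1)$-dimensional subspace $L$ is either a book, or is constant on each side of a hyperplane.
\end{lemma}

\begin{proof}
Choose the lift, and break ties, in a way which depends only on the polar angle about $L$. Almost every page is then a finite sum of distinct oriented half-hyperplanes. The common boundary of the pages is $k$ times $L$, for some integer $k$.

Suppose that two half-hyperplanes of one page induce opposite orientations on $L$. They must then be opposite to each other, since otherwise cutting the corner over a long piece of $L$ would contradict Lemma~\ref{pages}(a). So a non-empty page is either a hyperplane, or consists of half-hyperplanes all inducing the same orientation on $L$.

If $k=0$, the non-empty pages are hyperplanes. By \eqref{diff} they coincide, and we have the second alternative.

Otherwise, orient $L^\perp$ so that $k>0$. As a function of the angle, $u$ has a non-decreasing lift which increases by $k$ in one turn and whose jumps are at most $1/2$. Let $\vartheta$ be its generalised inverse, so that $\vartheta(c+k)=\vartheta(c)+2\pi$, and define $\tau_c$ and $H_c$ as before.

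Fix $t\in\R$. Truncating the lift at the levels $t$ and $t+1$ writes $u=u_1+u_2$, where $u_1$ accounts for the half-hyperplanes $H_c$ with $t<c<t+1$, and $u_2$ accounts for the others. We may deform $u_1$ by a flow while keeping $u_2$ fixed. By \eqref{comp}, the first family of half-hyperplanes is therefore stationary by itself. Thus $\int_t^{t+1}\tau_c\,dc=0$ for all $t$.

It follows that $\vartheta(t+1)-\vartheta(t)\in\{0,2\pi\}$ for almost every $t$. If $k\ge2$, the value $0$ must occur, and then the lift has a jump of size at least $1$. This is impossible. Hence $k=1$ and $u$ is a book.
\end{proof}

\begin{lemma}\label{dens}
If $u$ is a minimiser, then $\Theta_u(x)\ge1/2$ for every $x\in\Gamma_u$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lift}, it suffices to show that a homogeneous minimiser $v$ with $\Theta_v(0)<1/2$ takes values in a closed arc of length less than $1/2$. We argue by downward induction on the dimension of the subspace $L$ along which $v$ is invariant. If $\dim L\ge n-1$, the claim follows from Lemma~\ref{cyl}, since books have density $1/2$.

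Let $\dim L\le n-2$. The inductive hypothesis applies to the tangent maps of $v$ at points outside $L$. By Lemma~\ref{lift}, we get $\Gamma_v\subset L$. Since $\partial S$ is locally a flat chain of dimension $n-1$, it vanishes \cite[4.1.20]{Fed}.

Hence $v$ has a lift $w$ with $|Dw|=\mu_v$. This lift is homogeneous and, by \eqref{comp}, of least gradient. Its non-trivial superlevel sets are cones of least perimeter \cite{BDG}, and so have density at least $1$. By the coarea formula, the oscillation of $w$ is at most $\Theta_v(0)<1/2$.
\end{proof}

\subsection{Convergence to a book}

\begin{lemma}\label{conv}
Let $u_j$ be minimisers, with pages $T^j_c$ and vortex sets $\Gamma_j$. Suppose that $u_j\to b$ in $L^1_{\rm loc}(U)$, where $b$ is a book with spine $L$ and $\kappa(b)>0$.
\begin{itemize}
\item[(a)] We have $\Gamma_j\to L$ locally in $U$ in the Hausdorff sense. For almost every $c$, we have $T^j_c\to H_c$ as currents and $|T^j_c|\rightharpoonup|H_c|$.
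\item[(b)] Suppose that $U=\R^{n+1}$, the domains of the $u_j$ exhausting $\R^{n+1}$. Then any sequence of pages $T^j_{c_j}$ has a subsequence converging to a half-hyperplane with boundary $L$ and multiplicity one, oriented like the pages of $b$. The convergence holds for the currents, the masses and the supports, and it is smooth away from $L$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Near any point outside $L$, the values of $b$ lie in an arc of length less than $1/2$. By Lemma~\ref{lift}, $\Gamma_j$ eventually avoids each compact subset of $U\setminus L$. Locally in $U\setminus L$, the pages are then the boundaries of the superlevel sets of real lifts, and these lifts converge in $L^1$.

So if $\{b=c\}$ is a null set, then $T^j_c\to H_c$ in $U\setminus L$. The masses converge there because the pages are minimising. By \eqref{tube}, both convergences hold across $L$. In particular $\partial T^j_c\to\partial H_c$, and so every point of $L\cap U$ is a limit of points of $\Gamma_j$.

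(b) Pass to a subsequence with $c_j\to c$, and fix $c'\in(c,c+1)$ for which (a) holds. By \eqref{diff} and Lemma~\ref{pages}(b), along a further subsequence
\[
T^j_{c_j}\to T=H_{c'}+D\one_F .
\]
Here $F$ has locally finite perimeter and agrees with $\{b\in(c,c')\}$ outside $\{b=c\}$. Thus $\partial T=\partial H_{c'}$. Also, $T$ is supported in the closed wedge between the angles $\vartheta(c-)$ and $\vartheta(c+)$, whose opening is less than $\pi$.

In $\R^{n+1}\setminus L$, the current $T$ is minimising and the masses converge. By \eqref{tube}, the masses converge across $L$ as well. The current $T$ is also minimising across $L$. Indeed, by truncation it suffices to consider competitors $T+Dg$ with $g$ bounded, and setting $g=0$ within distance $\delta$ of $L$ costs $o(1)$ as $\delta\to0$.

Since $\partial T$ is a subspace, the mass ratios of $T$ centred at $0$ are monotone. They are bounded by Lemma~\ref{pages}(b). The tangent cones of $T$ at $0$ and at infinity are therefore minimising cones with boundary $L$ lying in the wedge. By boundary regularity, each of them is a half-hyperplane of multiplicity one. Hence the mass ratios are constant, and $T$ is itself such a half-hyperplane. The remaining assertions follow from interior monotonicity and regularity.
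\end{proof}

\subsection{Partial regularity of the vortex set: Theorem B}
Away from $\Gamma$, a minimiser locally has a real lift of least gradient, to which the classical theory \cite{BDG} applies. On $\Gamma$ we have the following description.

\begin{thmx}\label{B}
Let $u$ be a minimiser in an open subset of $\R^{n+1}$. Then $\Gamma_u$ is a disjoint union $\mathcal C\cup\mathcal F\cup\mathcal X$, where:
\begin{itemize}
\item[(i)] $\mathcal C$ is relatively open in $\Gamma_u$, and is an embedded $(n-1)$-dimensional submanifold of class $C^{1,\alpha}$ for every $\alpha<1$; at each point of $\mathcal C$ the tangent map is a unique book with $\kappa>0$, and near that point every page is a $C^{1,\alpha}$ hypersurface with boundary $\mathcal C$;
\item[(ii)] at each point of $\mathcal F$ some tangent map is a half jump;
\item[(iii)] $\mathcal X$ has Hausdorff dimension at most $n-2$.
\end{itemize}
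\end{thmx}

\begin{proof}
Let $\mathcal C$ be the set of points of $\Gamma_u$ at which some tangent map is a book with $\kappa>0$. Applying Theorem~\ref{A} to a suitable rescaling of $u$ gives (i). Let $\mathcal F$ be the set of points of $\Gamma_u$ at which some tangent map is a half jump. By the uniqueness in (i), it is disjoint from $\mathcal C$.

Let $x$ be any other point of $\Gamma_u$. By Lemma~\ref{dens}, its tangent maps have density at least $1/2$. By Lemma~\ref{cyl}, none of them is invariant along a subspace of dimension $n-1$. The stratification theorem now gives (iii).
\end{proof}

\subsection{Applications to area minimising hypersurfaces mod $p$: Theorem C}
A rectifiable $n$-cycle $T$ mod $p$ in a ball is the boundary mod $p$ of a $\Z/p\Z$-valued function of bounded variation \cite[4.2.26]{Fed}. Dividing this function by $p$ gives a map $u_T$ into $p^{-1}\Z/\Z\subset\T$. It is unique up to a constant, and $\mu_{u_T}=p^{-1}\|T\|$.

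A classical cone with $p$ sheets, made of half-hyperplanes with directions $\tau_i$ and multiplicities $q_i$, corresponds in this way to a book. Its value of $\kappa$ is the least eigenvalue of $p^{-1}\sum_iq_i\,\tau_i\otimes\tau_i$.

\begin{thmx}\label{C}
Let $T$ be an area minimising hypersurface mod $p$ in $B_2$, with $\partial T=0$ mod $p$. Then $u_T$ is a minimiser. Consequently:
\begin{itemize}
\item[(i)] Theorem~\ref{A} applies to $T$, with constants independent of $p$;
\item[(ii)] if $T_j$ are such hypersurfaces mod $p_j$, for arbitrary $p_j$, and $u_{T_j}\to u$ in $L^1_{\rm loc}$, then $u$ is a minimiser; moreover, near each point of the set $\mathcal C$ of $u$, and for large $j$, the current $T_j$ consists of $p_j$ embedded sheets with a common boundary, and these boundaries converge to $\mathcal C$ in $C^{1,\alpha}$.
\end{itemize}
\end{thmx}

\begin{proof}
Let $v$ be a circle-valued competitor for $u_T$ in $W$, with lift $w'$ and pages $T'_c$. For $t\in(0,1/p)$, let $v_t$ be the map with lift
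\[
p^{-1}\lfloor p(w'+t)\rfloor=p^{-1}\sum_{i=0}^{p-1}\lfloor w'+t+i/p\rfloor .
\]
It takes values in $p^{-1}\Z/\Z$, and it equals $u_T$ wherever $v$ does. It therefore defines a competitor mod $p$ for $T$. By \eqref{comp},
\[
\mu_{u_T}(W)\le\mu_{v_t}(W)\le p^{-1}\sum_{i=0}^{p-1}|T'_{-t-i/p}|(W).
\]
By \eqref{coarea}, the mean of the right hand side over $t$ is $\mu_v(W)$. Thus $u_T$ is a minimiser.

The pages of $u_T$ are constant on intervals of length $1/p$, and $T$ is congruent mod $p$ to the sum of these $p$ pages. Both consequences now follow from compactness and Theorem~\ref{A}, applied at small scales with $\gamma$ arbitrarily small. For (ii), interpolate with the $C^{1,\alpha'}$ bound for some $\alpha'>\alpha$.
\end{proof}

\part{Proof of Theorem A}
\setcounter{section}{3}
\setcounter{subsection}{0}

\subsection{The excess decay proposition}
A \emph{frame} $(L,N)$ consists of an $(n-1)$-dimensional subspace $L$ and a measurable family of unit vectors $N_c\in L^\perp$. For a minimiser with $0\in\Gamma$, define
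\[
\E(r;L,N)=r^{-n}\iint\one_{B_r}|\nu_c-N_c|^2+\Big(r^{-1}\sup_{x\in\Gamma\cap B_r}\dist(x,L)\Big)^3 .
\]
The cubic term is there to absorb one error in the height bound. It will decay for free.

\begin{prop}\label{decay}
Let $\kappa>0$ and $\alpha\in(0,1)$. There exist $\theta\in(0,1/20)$, $\eta>0$, $\eps_0>0$, $R\ge4$ and $C$, depending only on $n,\kappa,\alpha$, with the following property. Let $u$ be a minimiser in $B_R$ with $0\in\Gamma$. Suppose that $\int_{B_R}|u-b|_\T\le\eta$ for some book $b$ with $\kappa(b)\ge\kappa$. Suppose also that $\E(1;L,N)\le\eps^2$ for some frame $(L,N)$ and some $\eps\in(0,\eps_0]$. Then:
\begin{itemize}
\item[(a)] $\dist(x,L)\le C\eps$ for all $x\in\Gamma\cap B_{1/4}$;
\item[(b)] there is a frame $(L',N')$ with
\[
\E(\theta;L',N')\le\theta^{2\alpha}\eps^2,\qquad \dist(L,L')+\|N-N'\|_{L^2(\T)}\le C\eps ;
\]
\item[(c)] every page has mass less than $\frac34\omega_n$ in $B_1$, and is smooth with multiplicity one at the points of $B_1$ lying at distance at least $\theta/4$ from $\Gamma$.
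\end{itemize}
\end{prop}

Consider a sequence of such data with $R_j\to\infty$, $\eta_j\to0$ and $\eps_j\to0$. It suffices to prove the conclusions along a subsequence, with $\theta$ and $C$ depending only on $n,\kappa,\alpha$. We may assume that $u_j\to b$ in $L^1_{\rm loc}(\R^{n+1})$, where $\kappa(b)\ge\kappa$. Conclusion (c) is then immediate from Lemma~\ref{conv}.

From now on we mostly omit the index $j$. The letter $C$ denotes constants depending only on $n$ and $\kappa$. The symbol $o(1)$ denotes quantities which tend to zero as $j\to\infty$, uniformly in $c$, while all other parameters are fixed.

\subsection{Coordinates and balancing}
By Lemma~\ref{conv}(a), the normals $N^j$ converge in $L^2(\T)$ to those of $b$. Since $\kappa(b)>0$, the subspaces $L_j$ converge to the spine of $b$. After small rotations we may assume that they all equal $L=\{y=0\}$, where $x=(s,y)\in\R^{n-1}\times\R^2$.

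Replace $N_c$ by the unit vector in $L^\perp$ which minimises $\int_{B_1}|\nu_c-N_c|^2\,d|T_c|$. This does not increase the excess. Put
\[
\tau_c=-JN_c,\qquad r=y\cdot\tau_c,\qquad z=y\cdot N_c .
\]
Thus $(s,r,z)$ are orthonormal coordinates depending on $c$. On $T_c$ we write
\[
\nu_c=\nu_s+\nu_r\tau_c+\nu_zN_c,\qquad t=|\nu_c-N_c|,\qquad E_c=\int_{B_1}t^2\,d|T_c| .
\]
Note that $|\nu_s|\le t$, $|\nu_r|\le t$ and $1-\nu_z=t^2/2$.

By Lemma~\ref{conv}(b), we have $E_c=o(1)$. The same lemma shows that for each $\delta>0$ and all large $j$, the following hold in $B_2$ for \emph{every} page:
\begin{itemize}
\item $\Gamma\subset\{|y|<o(1)\}$ and $\spt T_c\subset\{|z|<o(1),\ r>-o(1)\}$;
\item in $\{r>\delta\}$, the page is the graph $z=f_c(s,r)$ of a solution of the minimal surface equation, with $\|f_c\|_{C^3}=o(1)$.
\end{itemize}
On this graph,
\begin{equation}\label{graph}
\nu_z\,d|T_c|=ds\,dr,\qquad(\nu_s,\nu_r)\,d|T_c|=-\nabla f_c\,ds\,dr .
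\end{equation}
Test functions of $(s,r)$ will be understood to be cut off away from this part of $\spt T_c$, so that they have compact support in $B_1$.

Let $\phi(s,r)$ be smooth, vanish unless $|s|<1/8$ and $r<1/8$, and be independent of $r$ on some interval $(-\infty,r_0)$ with $r_0>0$. For $e\in L^\perp$, the fields $X_c=\phi(s,r)e$ agree with one another near $\Gamma$. They satisfy
\[
\div_{T_c}X_c=(e\cdot\tau_c)\phi_r-(e\cdot N_c)(\nabla_s\phi\cdot\nu_s+\phi_r\nu_r)+O(t^2).
\]
By \eqref{graph}, $\int\phi_r\,d|T_c|=-\int\phi(s,0)\,ds+O(E_c)$. Hence Lemma~\ref{pages}(c) gives
\begin{equation}\label{force}
\Big(\int\phi(s,0)\,ds\Big)\int_\T\tau_c\,dc+\iint(\nabla_s\phi\cdot\nu_s+\phi_r\nu_r)N_c=O(\eps^2),
\end{equation}
with a constant depending on $\phi$. Taking one fixed $\phi$, we get $|\int_\T\tau_c\,dc|\le C\eps$.

Consider the map
\[
a\mapsto\int_\T\frac{\tau_c+a}{|\tau_c+a|}\,dc,\qquad a\in\R^2 .
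\]
Its differential at $0$ is $A_j=\int_\T N_c\otimes N_c\,dc$, and $A_j\ge\kappa/2$ for large $j$. By the inverse function theorem, the map has a zero $a$ with $|a|\le C\eps$. Replace $\tau_c$ by $(\tau_c+a)/|\tau_c+a|$, and change $N_c$ and the coordinates accordingly. Everything above remains true, and now
\begin{equation}\label{bal}
\int_\T\tau_c\,dc=0,\qquad\int_\T E_c\,dc\le C\eps^2 .
\end{equation}

\subsection{The boundary functional and the height bound}
For $\psi\in C_c^\infty(B_1)$, the field $J\nabla_y\psi$ is divergence free. By \eqref{diff}, the number
\[
\Lambda(\psi)=\int J\nabla_y\psi\cdot dT_c
\]
is independent of $c$. It is the action of the common boundary of the pages on the form $\pm\psi\,ds$, and so it depends only on the values of $\psi$ near $\Gamma$. We use this to extend $\Lambda$ to smooth functions whose support meets $\Gamma\cap B_1$ in a compact set.

Fix a non-increasing smooth function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Put $\chi_\delta(r)=\chi(r/\delta)$. If $\psi=\psi(s)$, then $\Lambda(\psi)=\Lambda(\psi\chi_\delta(r))$, and so \eqref{graph} gives
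\begin{equation}\label{degree}
\Lambda(\psi)=-\int\psi\,ds .
\end{equation}
By \eqref{bal} and the linearity of $\Lambda$, we also have the basic cancellation
\begin{equation}\label{cancel}
\int_\T\Lambda\big(\psi(s)\,y\cdot\tau_c\big)\,dc=0 .
\end{equation}

\begin{lemma}\label{height}
For all large $j$,
\[
\sup_{\Gamma\cap B_{1/4}}|y|\le C\eps,\qquad\iint\one_{B_{1/3}}z^2\le C\eps^2 .
\]
\end{lemma}

\begin{proof}
Fix $x_0=(s_0,y_0)\in\Gamma\cap B_{1/4}$, and for the moment centre the coordinates at $x_0$. Let $g\ge0$ be smooth and non-increasing on $[0,\infty)$, with $g=0$ near $[1/4,\infty)$ and $g'\le-1$ on $[0,1/9]$. Put
\[
G=g(|s|^2+r^2+z^2),\qquad G_0=g(|s|^2+r^2),\qquad m=\int_{\{r>0\}}G_0\,ds\,dr .
\]
The function $G$ is radial and independent of $c$. By Lemma~\ref{dens} and monotonicity, $\Theta_u(x_0,\cdot)\ge1/2$. Therefore
\begin{equation}\label{lower}
\iint G\ge m .
\end{equation}

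Let $\Psi(s,r)=-\int_r^\infty G_0(s,r')\,dr'$. Then $J\nabla_y\Psi=G_0N_c$, and so
\[
\int G_0\nu_z\,d|T_c|=\Lambda(\Psi).
\]
Since $G_0$ is even in $r$, we have
\[
\Psi=\Psi(s,0)+G_0(s,0)\,r+Z,\qquad|Z|\le C|r|^3,\qquad|\nabla_yZ|\le Cr^2 .
\]
We evaluate $\Lambda$ on each of the three terms. By \eqref{degree}, the first gives $m$. By \eqref{cancel}, the second gives zero after integration in $c$.

For the third, the bound on $\E(1;L,N)$ shows that $|y|\le2\eps^{2/3}$ on $\Gamma\cap B_1$. We may therefore multiply $Z$ by $\chi(|y|/3\eps^{2/3})$ without changing $\Lambda(Z)$. The product has $y$-gradient at most $C\eps^{4/3}$. By \eqref{tube}, its support has $|T_c|$-measure at most $C\eps^{2/3}$. Hence $|\Lambda(Z)|\le C\eps^2$.

Since $1-\nu_z=t^2/2$, we conclude that $\iint G_0\le m+C\eps^2$. Now $G_0-G\ge0$ everywhere, and $G_0-G\ge z^2$ in $B_{1/3}(x_0)$. Subtracting \eqref{lower} and returning to the original coordinates, we obtain
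\[
\iint\one_{B_{1/3}(x_0)}\big((y-y_0)\cdot N_c\big)^2\le C\eps^2 .
\]

The case $x_0=0$ is the second assertion. For general $x_0$, both balls contain $B_{1/12}$, in which every page has mass bounded below. Hence $\int_\T(y_0\cdot N_c)^2\,dc\le C\eps^2$. As $A_j\ge\kappa/2$, this gives $|y_0|\le C\eps$.
\end{proof}

This proves conclusion (a). Define $\sigma_c\ge1$ by
\[
\sigma_c^2=1+\eps^{-2}\Big(E_c+\int_{B_{1/3}}z^2\,d|T_c|\Big).
\]
Then
\begin{equation}\label{sigma}
\int_\T\sigma_c^2\,dc\le C,\qquad\eps\sigma_c=o(1).
\end{equation}

For a suitable $C$, the convex function $(|z|-C\eps)_+^2$ vanishes near $\Gamma\cap B_{1/4}$. Each page is stationary away from $\Gamma$. The mean value inequality for subharmonic functions on stationary varifolds \cite[\S17]{Sim83} therefore gives
\begin{equation}\label{sup}
|z|\le C\eps\sigma_c\qquad\text{on }\spt T_c\cap B_{1/5}.
\end{equation}

\subsection{The linearised problem}
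Let $D=\{|s|<1/8,\ 0<r<1/8\}$, and put
\[
v_c=f_c/\eps,\qquad\Phi_j=\int_\T v_cN_c\,dc .
\]
These functions are defined on $D\cap\{r>\delta\}$ for large $j$. By \eqref{sup} and the definition of $\sigma_c$,
\[
|v_c|\le C\sigma_c,\qquad\int_{D\cap\{r>\delta\}}|\nabla v_c|^2\le C\sigma_c^2 ,
\]
with $C$ independent of $\delta$. By interior estimates for the minimal surface equation, the functions $v_c/\sigma_c$ are bounded in $C^3_{\rm loc}(D)$, and $\Delta v_c=o(1)\sigma_c$ locally in $D$. Along a subsequence, $\Phi_j$ therefore converges in $C^2_{\rm loc}(D)$ to a harmonic map $\Phi:D\to\R^2$ with $\|\Phi\|_{W^{1,2}(D)}\le C$. Also $A_j\to A\ge\kappa$.

\emph{The boundary values.} Define an $\R^2$-valued distribution $\zeta_j$ on $\{|s|<1/8\}$ by
\[
\langle\zeta_j,\psi\rangle=-\eps^{-1}\Lambda(\psi(s)\,y).
\]
It records the mean displacement of $\Gamma$. We compute its component along $N_c$ on the page $T_c$, using
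\[
J\nabla_y(\psi\chi_\delta z)=\psi\,(\chi_\delta'\,zN_c-\chi_\delta\tau_c).
\]
The first term on the right is evaluated by \eqref{graph}. The second is estimated by \eqref{tube} and the Cauchy--Schwarz inequality. The result is
\begin{equation}\label{trace}
\Big|\langle\zeta_j,\psi\rangle\cdot N_c+\int_D\psi\,\chi_\delta'\,v_c\,ds\,dr\Big|\le C\sqrt\delta\,\sigma_c\sup|\psi| .
\end{equation}
Here $-\chi_\delta'$ is a probability density on $[\delta,2\delta]$.

Multiply the expression in \eqref{trace} by $N_c$ and integrate in $c$. Taking $\delta=1/32$ shows that the $\zeta_j$ are uniformly bounded measures, so we may assume that $\zeta_j\rightharpoonup\zeta$. Letting $j\to\infty$ and then $\delta\to0$ shows that $\Phi(\cdot,0)=A\zeta$ in the sense of traces.

\emph{The boundary condition.} By \eqref{bal}, the first term in \eqref{force} vanishes. Divide \eqref{force} by $\eps$. By \eqref{tube}, the region $\{r<\delta\}$ contributes $O(\sqrt\delta)$. On its complement we use \eqref{graph}. Letting $j\to\infty$ and then $\delta\to0$, we find
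\[
\int_D\nabla\Phi\cdot\nabla\phi=0 .
\]
The admissible $\phi$ are dense among the $W^{1,2}$ functions which vanish near $\partial D\cap\{r>0\}$. So the even reflection of $\Phi$ is harmonic. Consequently
\begin{equation}\label{neumann}
\|\Phi\|_{C^3(\{|s|\le1/10,\ 0\le r\le1/10\})}\le C,\qquad\partial_r\Phi(s,0)=0,\qquad\zeta=A^{-1}\Phi(\cdot,0).
\end{equation}

Now that $\zeta$ is known to be smooth, the pages can be treated one at a time. Let $D'=\{|s|<1/12,\ 0<r<1/12\}$.

\begin{lemma}\label{harm}
Fix $\delta>0$. For all large $j$ and every page, there is a harmonic function $\tilde v_c$ on $D'$ such that
\[
\tilde v_c(s,0)=\zeta(s)\cdot N_c,\qquad\|\tilde v_c\|_{C^2(\overline{D'})}\le C\sigma_c,\qquad\|v_c-\tilde v_c\|_{C^1(D'\cap\{r\ge\delta\})}\le o(1)\sigma_c .
\]
\end{lemma}

\begin{proof}
It suffices to check this along a subsequence of an arbitrary sequence $c=c_j$. We may assume that $v_c/\sigma_c\to v$ in $C^2_{\rm loc}(D)$ and that $N_c/\sigma_c\to q\in\R^2$. Then $v$ is harmonic and $\|v\|_{W^{1,2}(D)}\le C$. By \eqref{trace}, its trace is $\zeta\cdot q$. By \eqref{neumann} and the boundary Schauder estimate, $\|v\|_{C^2(\overline{D'})}\le C$. We can take
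\[
\tilde v_c=\sigma_cv+(A^{-1}\Phi)\cdot(N_c-\sigma_cq). \qedhere
\]
\end{proof}

\subsection{Non-concentration of the excess at the spine}

\begin{lemma}\label{noncon}
For all small $\delta>0$,
\[
\limsup_{j\to\infty}\ \eps^{-2}\iint\one_{B_{1/20}\cap\{r<\delta\}}\,t^2\le C\sqrt\delta .
\]
\end{lemma}

\begin{proof}
Let $\phi=\psi(s)\chi_\delta(r)$, where $\psi\ge0$ is supported in $\{|s|<1/12\}$ and equals $1$ on $\{|s|\le1/20\}$. Apply Lemma~\ref{pages}(c) to the fields $X_c=\phi\,(0,y)$, which agree with one another near $\Gamma$. This gives
\[
\iint\Big[\phi\,(1+|\nu_s|^2)+r\phi_r-(r\nu_r+z\nu_z)(\nabla_s\phi\cdot\nu_s+\phi_r\nu_r)\Big]=0 .
\]
Next, $J\nabla_y(r\phi)=(\phi+r\phi_r)N_c$, and $r\phi=\psi(s)\,y\cdot\tau_c$ near $\Gamma$. So \eqref{cancel} gives
\[
\iint(\phi+r\phi_r)\,\nu_z=0 .
\]
Subtracting the second identity from the first, we obtain
\begin{align*}
\iint\phi\Big(\frac{t^2}2+|\nu_s|^2\Big)
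&=\iint r\phi_r(\nu_z-1+\nu_r^2)\\
&\quad+\iint(r\nu_r+z\nu_z)\,\nabla_s\phi\cdot\nu_s\\
&\quad+\iint z\,\nu_z\nu_r\,\phi_r .
\end{align*}
We estimate the three terms on the right for large $j$, using \eqref{sigma} throughout. On the strip $\{|s|<1/12,\ \delta\le r\le2\delta\}$, Lemma~\ref{harm} gives
\begin{equation}\label{strip}
|\nabla v_c|\le C\sigma_c,\qquad|v_c-\zeta\cdot N_c|\le C\delta\sigma_c .
\end{equation}

The first integrand is supported over the strip and is bounded by $Ct^2$. By \eqref{strip}, the first term is at most $C\delta\eps^2$.

In the second term, $|r|\le2\delta$, and $|z|\le C\eps\sigma_c$ by \eqref{sup}. By \eqref{tube} and the Cauchy--Schwarz inequality, this term is at most $C\sqrt\delta\,\eps^2$.

The third term is also supported over the strip, where $\nu_z=1-o(1)$. By \eqref{graph} and \eqref{strip}, it equals
\[
-\eps^2\int_\T\int_D\psi\chi_\delta'\,\nu_z\,v_c\,\partial_rv_c\,ds\,dr\,dc=-\eps^2\int_D\psi\chi_\delta'\;\zeta\cdot\partial_r\Phi_j\,ds\,dr+O(\delta)\eps^2 .
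\]
On the strip, $\partial_r\Phi_j\to\partial_r\Phi$ uniformly, and $|\partial_r\Phi|\le C\delta$ by \eqref{neumann}. So the third term is at most $C\delta\eps^2$.
\end{proof}

\subsection{Completion of the proof of Proposition~\ref{decay}}
Let $M=D\zeta(0)$ and $L'=\{(s,\eps Ms):s\in\R^{n-1}\}$. Fix $\theta<1/20$ and a small $\delta>0$. With $\tilde v_c$ as in Lemma~\ref{harm}, consider the vector
\[
n_c=N_c-\eps\big(\nabla_s\tilde v_c(0)+\partial_r\tilde v_c(0)\,\tau_c\big).
\]
Since $\nabla_s\tilde v_c(0)=M^TN_c$, we have
\[
n_c\cdot(s,\eps Ms)=-\eps^2\,\partial_r\tilde v_c(0)\,\tau_c\cdot Ms .
\]
Also $|n_c|=1+O(\eps^2\sigma_c^2)$. So $n_c$ lies within $C\eps^2\sigma_c^2=o(1)\eps\sigma_c$ of a unit vector $N'_c$ orthogonal to $L'$.

On $\spt T_c\cap B_\theta\cap\{r\ge\delta\}$, Lemma~\ref{harm} gives $|\nu_c-N_c'|\le(C\theta+o(1))\eps\sigma_c$. On the rest of $\spt T_c\cap B_\theta$, we use $|N'_c-N_c|\le C\eps\sigma_c$ and \eqref{tube}. Together these give
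\[
\int_{B_\theta}|\nu_c-N'_c|^2\,d|T_c|\le\big(C\theta^{n+2}+C\delta+o(1)\big)\eps^2\sigma_c^2+2\int_{B_\theta\cap\{r<\delta\}}t^2\,d|T_c| .
\]
Replace $N'_c$ by the unit vector orthogonal to $L'$ which minimises the left hand side. This choice is measurable in $c$ and independent of $\delta$. Integrate in $c$, let $j\to\infty$, and then let $\delta\to0$. By \eqref{sigma} and Lemma~\ref{noncon},
\[
\limsup_{j\to\infty}\ \eps^{-2}\theta^{-n}\iint\one_{B_\theta}|\nu_c-N_c'|^2\le C\theta^2 .
\]

By Lemma~\ref{height}, the set $\Gamma\cap B_\theta$ lies within $C\eps$ of $L'$. The cubic term in $\E(\theta;L',N')$ is therefore at most $(C\eps/\theta)^3=o(1)\eps^2$. Choosing $\theta=\theta(n,\kappa,\alpha)$ with $C\theta^2\le\frac12\theta^{2\alpha}$ gives the first inequality in (b).

Clearly $\dist(L,L')\le C\eps$. Finally, every page has mass at least $\omega_n\theta^n/4$ in $B_\theta$ for large $j$. Comparing $\E(\theta;L',N')$ with the excess of the original frame therefore bounds $\|N-N'\|_{L^2}$ by $C(n,\kappa,\alpha)\eps$. This completes the proof of Proposition~\ref{decay}. \qed

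\subsection{Proof of Theorem~\ref{A}}
Let $\theta,\eta,\eps_0,R$ be given by Proposition~\ref{decay} with $\kappa/2$ in place of $\kappa$. By compactness, we may decrease $\eta$ so that the following holds: no map which is constant on each side of a hyperplane through $0$ lies within $\eta$, in $L^1(B_R)$, of a book $b'$ with $\kappa(b')\ge\kappa/2$. Set $r_k=\theta^k/R$ and $\rho=r_0/2$. In this section $C$ depends on $n,\kappa,\alpha$.

It suffices to prove the conclusions for large $j$ when $u_j\to b$ in $L^1(B_2)$, where $b$ is a book with spine $L$, normals $N^b$ and $\kappa(b)\ge\kappa$. For $x\in\Gamma_j\cap B_1$, put $u_{x,k}=u_j(x+r_k\,\cdot)$. Call $k$ \emph{good for $x$} if $u_{x,k}$ lies within $\eta$, in $L^1(B_R)$, of a book $b'$ with $\kappa(b')\ge\kappa/2$.

By Lemma~\ref{conv}(a) and dominated convergence, there are positive numbers $\eps_j\to0$ such that $u_{x,0}$ satisfies $\E(1;L,N^b)\le\eps_j^2$ for all $x\in\Gamma_j\cap B_1$. Suppose that $0,\dots,k-1$ are good for $x$. Then Proposition~\ref{decay} gives frames $(L_i,N^{(i)})$ for $0\le i\le k$, starting from $(L,N^b)$, such that the excess of $u_{x,i}$ satisfies
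\begin{equation}\label{iter}
\E(1;L_i,N^{(i)})\le\theta^{2\alpha i}\eps_j^2 ,
\end{equation}
and, for $i<k$,
\begin{equation}\label{cauchy}
\dist(L_i,L_{i+1})+\|N^{(i)}-N^{(i+1)}\|_{L^2}\le C\theta^{\alpha i}\eps_j .
\end{equation}

We shall use the following observation twice.

\begin{itemize}
\item[($*$)] Suppose that a sequence of rescalings at good scales converges to a homogeneous minimiser $v$, that their excesses tend to zero, and that their frames converge to $(L_\infty,N^\infty)$. Then $v$ is the book with spine $L_\infty$ and normals $N^\infty$.
\end{itemize}

Indeed, \eqref{diff} shows that $v$ is invariant along $L_\infty$. By Lemma~\ref{cyl} and the choice of $\eta$, it is a book with $\kappa(v)>0$. Lemma~\ref{conv}(a) identifies its normals, and these determine it.

\emph{All scales are good.} We claim that for large $j$, every $k$ is good for every $x\in\Gamma_j\cap B_1$. If not, then along a subsequence there are points $x_j$ and least indices $k_j$ which are not good for $x_j$. For fixed $k$ we have $u_{x_j,k}\to b$, so $k_j\to\infty$.

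By Lemma~\ref{dens} and monotonicity, for all $r\le1/2$,
\[
\tfrac12\le\Theta_{u_j}(x_j,r)\le\Theta_{u_j}(x_j,\tfrac12)\to\tfrac12 .
\]
Hence a subsequence of $u_{x_j,k_j-1}$ converges to a homogeneous minimiser $v$. By \eqref{iter}, \eqref{cauchy} and ($*$), we have $v=b$. But then $u_{x_j,k_j}\to b$ as well, so $k_j$ is good for large $j$. This contradiction proves the claim.

\emph{Proof of (ii).} Fix a large $j$ and a point $x\in\Gamma\cap B_1$. By \eqref{cauchy}, the frames converge to a frame $(L^x,N^x)$, and
\[
\dist(L_k,L^x)+\|N^{(k)}-N^x\|_{L^2}\le C\theta^{\alpha k}\eps_j .
\]
By ($*$), every tangent map at $x$ is the book with this frame. Taking $k=0$ shows that $\kappa(b^x)\ge\kappa/2$ for large $j$. The decay estimate follows from \eqref{iter} and Lemma~\ref{pages}(b).

\emph{Proof of (i).} Let $x,x'\in\Gamma\cap B_1$ with $0<|x-x'|<r_0/4$. Choose $k$ with $r_{k+1}/4\le|x-x'|<r_k/4$, and apply Proposition~\ref{decay}(a) to $u_{x,k}$. We get
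\begin{equation}\label{flat}
\dist(x'-x,L^x)\le C\eps_j|x'-x|^{1+\alpha},\qquad\dist(L^x,L)\le C\eps_j .
\end{equation}
Since also $\Gamma_j\to L$, the orthogonal projection onto $L$ is injective on $\Gamma\cap B_{3/4}$ for large $j$, and its inverse has small Lipschitz constant.

By the constancy theorem, the common boundary of the pages projects to an integer multiple of $L$ over $L\cap B_{2/3}$. By Lemma~\ref{conv}(a), this integer is $\pm1$ for large $j$. So $\Gamma$ is the graph of a function $\zeta$ defined on all of $L\cap B_{2/3}$.

By \eqref{flat}, the function $\zeta$ has a first order Taylor expansion at every point, with remainder at most $C\eps_j|s-s'|^{1+\alpha}$. Hence $\zeta\in C^{1,\alpha}$, and $\|\zeta\|_{C^{1,\alpha}}\to0$ as $j\to\infty$. By the constancy theorem for flat chains \cite[4.1.31]{Fed}, the boundary of each page is this graph with multiplicity one.

\emph{Proof of (iii).} Let $x'\notin\Gamma$ lie within $\rho$ of $\Gamma\cap B_{1/2}$, and let $x$ be a nearest point of $\Gamma$. Choose $k$ with $r_{k+1}/2\le|x'-x|<r_k/2$. Proposition~\ref{decay}(c), applied to $u_{x,k}$, shows that every page is smooth with multiplicity one near $x'$.

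At a point $x\in\Gamma$, each page is area minimising with $C^{1,\alpha}$ boundary of multiplicity one, so the boundary regularity theorem applies. Its second alternative would give the page density at least $1$ at $x$. This is excluded by the mass bound in Proposition~\ref{decay}(c), which holds at every scale $r_k$. The first alternative therefore holds, and the proof is complete. \qed

\end{document}
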